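\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage[shortlabels]{enumitem}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\II}{\mathrm{I}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\bl}{\boldsymbol{\lambda}}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1.}}

\title[Few Products, Many Sums in Prime Fields]{The Few Products, Many Sums Estimate in Prime Fields with its Applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a set $A$ in the prime field $\F=\F_p$ with $|A\cdot A|\leq K|A|$ and $|A|\leq p^c$ satisfies
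\[|A+A|\geq (2K)^{-C}|A|^{2-\varepsilon},\]
where $c,C>0$ depend only on $\varepsilon$. The exponent $2$ is optimal. The proof combines the Szemer\'edi-Trotter estimate in $\F^2$ with a new entropy inequality that imitates carrying in binary addition. The same method gives cancellation in Gauss sums over every multiplicative subgroup of size at least $p^{\exp(-(\log\log p)^{1/500})}$, beyond Bourgain's range $p^{C/\log\log p}$. It also lowers the bound in Waring's problem modulo $p$ from exponential to quasi-polynomial.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Overview}
Let $\F=\F_p$, where $p$ is an odd prime. Miao-Xie \cite{MX} and Lewko \cite{Lew} recently showed that a set of points $\mathcal{P}$ and a set of lines $\mathcal{L}$ in $\F^2$ have
\begin{equation}\label{eq:ST}
\mathcal{I}(\mathcal{P},\mathcal{L})\lesssim \frac{|\mathcal{P}||\mathcal{L}|}{p}+|\mathcal{P}|^{2/3}|\mathcal{L}|^{2/3}+|\mathcal{P}|+|\mathcal{L}|
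\end{equation}
incidences. Since the work of Bourgain-Katz-Tao \cite{BKT}, a main reason for seeking such a bound has been the sum-product problem. The argument of Elekes turns \eqref{eq:ST} into $|A+A||A\cdot A|\gtrsim|A|^{5/2}$ for $|A|\leq p^{2/3}$, see \cite{MX}. Thus a set with $|A\cdot A|\leq K|A|$ has $\gtrsim K^{-1}|A|^{3/2}$ sums.

Although \eqref{eq:ST} is sharp, such a set is expected to have almost $|A|^2$ sums. This is the \emph{few products, many sums} problem, also called the weak Erd\H{o}s-Szemer\'edi conjecture, see \cite{MRSS}. For integers it was solved by Chang \cite{Ch} when $K$ is bounded, and by Bourgain-Chang \cite{BC} with polynomial dependence on $K$. Over $\mathbb{C}$ it follows from the subspace theorem and the work of Gowers-Green-Manners-Tao \cite{GGMT}, see Mudgal \cite{Mud}. These proofs use valuations and heights, which $\F$ does not have. In $\F$ the problem has been open even for a multiplicative subgroup $\Gamma$. Heath-Brown-Konyagin \cite{HBK} obtained the exponent $3/2$ for $|\Gamma+\Gamma|$ by Stepanov's method, and Shkredov-Vyugin \cite{SV} raised it to $5/3$.

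In this paper, we obtain the optimal exponent for all sets whose size is at most a small power of $p$.

\begin{theorem}\label{thm:main}
For every $0<\varepsilon<1$ there are $c,C>0$ with the following property. If $A\subset\F^*$ is non-empty, $|A|\leq p^c$ and $|A\cdot A|\leq K|A|$, then every $B\subset\F$ with $|B|\leq|A|^{1/\varepsilon}$ satisfies
\[|A+B|\geq(2K)^{-C}|A|^{1-\varepsilon}|B|.\]
In particular, $|A\pm A|\geq (2K)^{-C}|A|^{2-\varepsilon}$.
\end{theorem}

Our constant $c$ is very small, and the conjectured range $|A|\leq p^{1/2}$ remains open. Since $C$ is large, the theorem does not improve the exponents of \cite{Lew} for $\max\{|A+A|,|A\cdot A|\}$.

We deduce Theorem \ref{thm:main} from a growth estimate for dilates. Here $\HH$ is Shannon entropy and $\dist$ is the entropic Ruzsa distance, recalled in Section \ref{sec:notation}.

\begin{theorem}\label{thm:dilate}
Let $k$ be an integer larger than an absolute constant. Assume $\Lambda\subset\F^*$ satisfies $|\Lambda\cdot\Lambda|\leq K|\Lambda|$ and one of the conditions
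\[{\rm(a)}\ \ \log|\Lambda|\geq\exp(\exp(k^{160}))\log 2K,\qquad\quad{\rm(b)}\ \ \log|\Lambda|\geq\exp(k^{160})(\log 2K)^7.\]
Let $U$ be an $\F$-valued random variable with $2^k\leq\HH(U)\leq\min\{2^{k/5}\log|\Lambda|,\,0.9\log p\}$. Then there is $\lambda\in\Lambda$ such that
\[\dist(U,\lambda U)\geq k^{-400}\,\HH(U).\]
\end{theorem}

The estimate \eqref{eq:ST} gives a lower bound of order at most $\log|\Lambda|$ here. In Theorem \ref{thm:dilate} the lower bound is almost proportional to $\HH(U)$, even when $\HH(U)$ is much larger than $\log|\Lambda|$.

Our proof starts from the entropy method of Gowers-Green-Manners-Tao \cite{GGMT,GGMT2}. From them we take the fibring inequality, and the idea of passing to sums and fibres until the doubling is minimal, which makes certain sums almost independent. Their last step needs bounded torsion. This is why applications of their theorem, such as Lewko's work on the Vinogradov system \cite{Lew2}, concern fields of fixed characteristic. We replace that step by a carrying inequality (Theorem \ref{thm:carry}). It shows that a minimizer behaves like a ball in a lattice, in the sense that a long sum of its copies is absorbed by a much shorter sum of dilates by powers of $2$.

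If Theorem \ref{thm:dilate} failed, the elements of $\Lambda$ would act on this lattice like algebraic integers with bounded conjugates. By \eqref{eq:ST} there would be many additive relations among their powers. The congruence $(\sum x_i)^\ell\equiv\sum x_i^\ell\bmod\ell$ for small primes $\ell$ then produces a short non-zero sum which is divisible by a huge integer. The quotient maps the ball injectively into a smaller ball, which is impossible. This use of the congruence comes from Dobrowolski's work on Lehmer's problem \cite{Dob}, whose theorem was applied to Gauss sums by Konyagin \cite{Kon}. The lattice is only a guide, and every step below is carried out with entropy inequalities.

\subsection{Applications}
We give three applications. The first follows from Theorem \ref{thm:main} and the other two from Theorem \ref{thm:dilate}.

\subsubsection{Iterated sumsets}
Repeated use of incidence estimates gives lower bounds for $|mA|$ whose exponent grows like $\log m$. For sets with few products we get the optimal exponent $m$.

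\begin{corollary}\label{cor:many}
For $m\geq2$ and $0<\varepsilon<1$ there are $c,C>0$ such that every non-empty $A\subset\F^*$ with $|A|\leq p^c$ and $|A\cdot A|\leq K|A|$ satisfies $|mA|\geq(2K)^{-C}|A|^{m-\varepsilon}$.
\end{corollary}

\subsubsection{Gauss sums}
Bourgain-Glibichuk-Konyagin \cite{BGK} used the sum-product theorem to show that multiplicative subgroups of size $p^\varepsilon$ are equidistributed. Bourgain \cite{Bou} extended this to $|\Gamma|\geq p^{C/\log\log p}$, which to our knowledge is the widest range known for all primes. In these arguments each doubling of the number of summands gains a bounded power of $|\Gamma|$, so a better incidence estimate affects only the constant $C$. Theorem \ref{thm:dilate} removes this limitation.

\begin{theorem}\label{thm:gauss}
Let $\Gamma\subset\F^*$ be a subgroup with $|\Gamma|\geq p^{\exp(-(\log\log p)^{1/500})}$. Then
\[\max_{\xi\in\F^*}\Big|\sum_{x\in\Gamma}e_p(\xi x)\Big|\lesssim|\Gamma|\exp\big(-(\log p)^{1/10}\big).\]
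\end{theorem}

For every fixed $D$ and large $p$, this covers all subgroups with $|\Gamma|\geq p^{1/(\log\log p)^D}$.

\subsubsection{Waring's problem}
If $|\Gamma|\geq p^\varepsilon$, then every element of $\F$ is a sum of $\exp(\mathcal{O}(1/\varepsilon))$ elements of $\Gamma$, by Glibichuk-Konyagin \cite{GK}. We make the dependence on $1/\varepsilon$ quasi-polynomial.

\begin{theorem}\label{thm:waring}
Let $0<\varepsilon<1$ and let $p$ be sufficiently large in terms of $\varepsilon$. If $\Gamma\subset\F^*$ is a subgroup with $|\Gamma|\geq p^\varepsilon$, then $m\Gamma=\F$ for some $m$ with $\log m\lesssim(\log(2/\varepsilon))^{401}$.
\end{theorem}

\subsection{Notations}\label{sec:notation}
Both $x\lesssim y$ and $x=\mathcal{O}(y)$ mean $|x|\leq Cy$ with $C$ absolute, unless a subscript shows a dependence. We write $mA$, $A^{(m)}$ and $A^m$ for the $m$-fold sumset, product set and Cartesian power, and $e_p(x)=e^{2\pi ix/p}$. All random variables take finitely many values, and $\II(\cdot\,;\cdot)$ is mutual information. For $\F$-valued $U,V$ with independent copies $U',V'$, put
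\[\dist(U,V):=\HH(U'-V')-\tfrac12\HH(U)-\tfrac12\HH(V).\]
This quantity depends only on the two laws. It is symmetric, satisfies the triangle inequality, and obeys $|\HH(U)-\HH(V)|\leq2\dist(U,V)$ and $\dist(U,-V)\leq3\dist(U,V)$, see \cite{Tao}.

\section{Entropy Decomposition}\label{sec:entropy}
A \emph{source} is an $\F$-valued random variable $X$ together with a random variable $\omega$, called its \emph{label}. It is \emph{symmetric} if the conditional laws of $X$ and of $-X$ given $\omega$ have the same distribution as random measures. Independent sources have independent labels, and their sum carries both labels. \emph{All entropies and mutual informations are conditional on the labels of the sources involved.} In particular, we set
\[h(X):=\HH(X\mid\omega),\qquad d(X):=h(X+X')-h(X),\]
where $X'$ is an independent copy of $X$. For independent sources $U,V$, define
\[[U:V]:=h(U+V)-h(V)=\II(U;U+V)\geq0.\]
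This is small when $U$ is absorbed by $V$. The two sides of a bracket are always taken to be independent.

\begin{lemma}\label{lem:bracket}
The following hold for independent sources $U,V,W$.
\begin{enumerate}[\rm(i)]
\item $h(U)\leq h(V)+[U:V]$ and $[U:V+W]\leq[U:V]$.
\item $[U:W]\leq[U:V]+[V:W]$.
\item Enlarging the label of $U$ does not increase $[U:V]$.
\item If $U_1,\dots,U_n$ are arbitrarily dependent and have a common label, and $V_1,\dots,V_n$ are independent, then $[\sum U_i:\sum V_i]\leq\sum[U_i:V_i]$.
\item If $U_1,\dots,U_n$ are independent, then $[\sum U_i:V]\leq\sum[U_i:V]$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) follows from $h(U)\leq h(U+V)$ and data processing. It gives $[U+V:W]=[U:V+W]+[V:W]$, with the first term at most $\min\{[U:V],[U:W]\}$, and this proves (ii) and (v). Part (iii) holds because conditioning reduces entropy. The left side of (iv) is at most $\II((U_i)_i;(U_i+V_i)_i)\leq\sum(h(U_i+V_i)-h(V_i))$.
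\end{proof}

We will use Lemma \ref{lem:bracket} freely. Let $S_n=S_n(X)$ be a sum of $n$ independent copies of $X$, and put
\[h_n:=h(S_n),\qquad e_n:=[X:S_n]=h_{n+1}-h_n.\]
Then $e_n$ is non-increasing and $[S_m:S_n]\leq me_n$. With independent copies $S_m^{(l)}$ of $S_m$, we also put
\[D(m,L):=\sum_{0\leq l<L}2^lS_m^{(l)}.\]

Take independent copies $X_1,\dots,X_n$ of $X$. A \emph{descendant of order $n$} is a linear form in the $X_i$, labelled by all their labels and by the values of some further linear forms. Its entropy is at most $nh(X)$, and it is symmetric if $X$ is. A descendant of a descendant is again a descendant, and the orders multiply. The next lemma is a version of the fibring inequality of \cite{GGMT}.

\begin{lemma}\label{lem:fibring}
Let $c_1,\dots,c_n\in\F^*$ and $W_j=\sum_{i\leq j}c_iX_i$. Let $Y_j$ be the descendant $X_j$ with the additional label $W_j$. Then
\begin{equation}\label{eq:fibring}
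h(W_n)+\sum_{j=2}^nh(Y_j)=nh(X),\qquad d(W_n)+\sum_{j=2}^nd(Y_j)+J\leq nd(X).
\end{equation}
Here $J=\II\big(W_n;(X_i+X_i')_{i\leq n}\mid W_n+W_n'\big)\geq0$, where primes denote an independent copy of the whole family.
\end{lemma}
\begin{proof}
Conditioning $X_j$ on $W_n,X_{j+1},\dots,X_n$ has the same effect as conditioning it on $W_j$. So the first formula is the chain rule. In the same way, with $V=(X_i+X_i')_{i\leq n}$,
\[nh(X+X')=\HH(V)=h(W_n+W_n')+J+\HH(V\mid W_n,W_n')\geq h(W_n+W_n')+J+\sum_{j=2}^nh(Y_j+Y_j').\]
Subtracting the first formula gives the second.
\end{proof}

When all $c_i=1$, we denote $J$ by $J_n(X)$. In this case $h(Y_j)=h(X)-e_{j-1}$. Data processing gives $J_n(S_m)\leq J_{nm}(X)$.

Suppose that the quantities $J_n$ are small. Index copies of $X$ by the vertices of a cube of dimension $b$. Given the total, the sums over $b$ facets in different directions are then almost independent. Hence their sum behaves like $b$ independent terms. On the other hand, its coefficients are at most $b$, so it can be written with only $\mathcal{O}(\log b)$ binary digits. The following inequality records the resulting gain.

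\begin{theorem}\label{thm:carry}
Let $X$ be a symmetric source and $\tau\geq2$ a power of $2$. Put $u=2^{\tau^3}$ and $t=3\log_2\tau+1$. Let $Z$ be the descendant $X_1+\dots+X_u$ with the additional label $X_1+\dots+X_{2u}$. Assume $J_m(X)\leq\kappa$ for $m\leq\tau^2u$ and $J_m(Z)\leq\kappa$ for $m\leq\tau^2$. Then for all integers $a\geq1$, $1\leq r\leq\tau^2$ and $n\geq u$,
\begin{equation}\label{eq:carry}
[S_a:D(n,t)]\lesssim a\,e_{ru}+ru\,e_{\tau^2u/2}+t\tau u\,e_n+\frac{h(D(n,t))-h(Z)}{\tau}+\tau^3\kappa.
\end{equation}
\end{theorem}
\begin{proof}
Write $Z_r=S_r(Z)$, and note that $h(Z)=2h_u-h_{2u}\leq h(D(n,t))$.

\step{I} We show that for all $a\geq1$ and $r\leq\tau^2$,
\begin{equation}\label{eq:step1}
[S_a:Z_r]\leq2a\,e_{ru}+\kappa.
\end{equation}
The source $Z_r$ is a sum $U$ of $ru$ copies of $X$, additionally labelled by $r$ block totals. Let $U'$ be the sum of the other $ru$ copies. The block totals determine $U+U'$. They are in turn determined by the sums of $ru$ pairs, each pair having one summand from $U$ and one from $U'$. Hence $h(Z_r)\geq\HH(U\mid U+U')-\kappa$ and $h(S_a+Z_r)\leq\HH(S_a+U\mid U+U')$. It follows that
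\[[S_a:Z_r]\leq\HH(S_a+U,\,U'-S_a)-\HH(U,U')+\kappa\leq[S_a:U]+[-S_a:U']+\kappa,\]
and symmetry gives \eqref{eq:step1}.

\step{II} Construction of a source $N$ which absorbs $Z$.

For each cell $(i,j)\in\{1,\dots,\tau\}^2$, take $2u$ independent copies $X_v^{ij}$ of $X$, indexed by $v=(v_0,\dots,v_{\tau^3})\in\{0,1\}^{\tau^3+1}$. Add the total of each cell to the label. The cells remain independent given the label. Put $T_b^{ij}=\sum_{v_b=1}X_v^{ij}$. The entries of the array $G=(T_0^{ij})$ are independent copies of $Z$. For $b\geq1$, the variable $T_b^{ij}$ is determined by the sums along the edges of the cube in direction $0$. Therefore
\begin{equation}\label{eq:cell}
\II\big(T_0^{ij};(T_b^{ij})_{b\geq1}\big)\leq J_u(X)\leq\kappa.
\end{equation}

Let $U_b=\sum_{j\geq2}T_b^{1j}$ and $V_b=\sum_{i\geq2}T_b^{i1}$. By permuting the coordinates of $v$, we see that any sum of $m$ distinct $U_b$, or of $m$ distinct $V_b$, has the same entropy $g(m)$. By pigeonholing, choose $1\leq m\leq\tau^3$ such that
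\[g(m+1)-g(m)\leq\rho:=\frac{g(\tau^3+1)-g(1)}{\tau^3},\]
and set $N=\sum_{b=1}^m(U_b+V_b)$. By \eqref{eq:cell}, $\II(N;G)\leq2\tau\kappa$ and
\begin{equation}\label{eq:row}
\HH(N+U_0)-\HH(N)\leq\II(U_0;U_0+N)\leq\II(U_0;U_0+U_1+\dots+U_m)\leq\rho+\tau\kappa.
\end{equation}
The same bound holds for $V_0$.

Let $R=T_0^{11}+U_0$, $C=T_0^{11}+V_0$ and $W$ be the sums of the first row, the first column and all entries of $G$. We claim that
\begin{equation}\label{eq:grid}
\II(R;C\mid W)\leq\tau\kappa.
\end{equation}
For dyadic $i\leq\tau$, let $R_i$ be the total and $\mathbf{C}_i$ the vector of column sums of the first $i$ rows. The upper and lower halves of these rows are independent, so for $i\geq2$,
\[\II(R_1;\mathbf{C}_i\mid R_i)\leq\II(R_{i/2};\mathbf{C}_i\mid R_i)+\II(R_1;\mathbf{C}_{i/2}\mid R_{i/2}).\]
Pairing the two halves within each column bounds the first term on the right by $J_{i\tau/2}(Z)\leq\kappa$. Iteration gives \eqref{eq:grid}.

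Now put $Y=N-T_0^{11}$, a difference of independent sources. Since $Y+R=N+U_0$ and $Y+C=N+V_0$, \eqref{eq:row} bounds both $\HH(Y\mid R)$ and $\HH(Y\mid C)$ by $\HH(N)+\rho+\tau\kappa$. Also $\HH(Y\mid R,C,W)\geq\HH(N\mid G)\geq\HH(N)-2\tau\kappa$. From the inequality $\II(Y;R\mid W)\leq\II(Y;R\mid C,W)+\II(R;C\mid W)$ we obtain
\[\HH(Y\mid W)\leq\HH(Y\mid R)+\HH(Y\mid C)-\HH(Y\mid R,C,W)+\tau\kappa\leq\HH(N)+2\rho+5\tau\kappa.\]
Moreover $\II(Y;W)\leq\II(T_0^{11};W)+\II(N;G)$, and $\II(T_0^{11};W)=[Z:Z_{\tau^2-1}]\leq[S_u:Z_{\tau^2-1}]$. By symmetry and \eqref{eq:step1},
\begin{equation}\label{eq:step2}
[Z:N]=\HH(Y)-\HH(N)\leq2u\,e_{\tau^2u/2}+2\rho+8\tau\kappa.
\end{equation}

\step{III} Binary expansion.

Both $N$ and $U_0+\dots+U_{\tau^3}$ are linear forms in at most $4\tau u$ copies of $X$, with integer coefficients in $[0,2^t)$. Hence each can be written as $\sum_{l<t}2^lA_l$, where every $A_l$ is a sum of at most $4\tau u$ distinct copies. Lemma \ref{lem:bracket} gives
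\[[N:D(n,t)]\leq4t\tau u\,e_n,\qquad g(\tau^3+1)\leq h(D(n,t))+4t\tau u\,e_n.\]
We also have $g(1)\geq h(Z)$. Inserting these bounds, \eqref{eq:step1} and \eqref{eq:step2} into
\[[S_a:D(n,t)]\leq[S_a:Z_r]+r[Z:N]+[N:D(n,t)]\]
proves \eqref{eq:carry}.
\end{proof}

Every source has $d(X)\leq h(X)$. Our first use of Theorem \ref{thm:carry} is to show that any fixed saving in this inequality can be amplified.

\begin{proposition}\label{prop:amplify}
For $0<\varepsilon<1$ there is $C_1=C_1(\varepsilon)$, and for $0<\gamma_0\leq1/2$ there is $Q_1=Q_1(\varepsilon,\gamma_0)$, such that the following holds. Every symmetric source $X^0$ with $h(X^0)>0$ and $d(X^0)\leq(1-\varepsilon)h(X^0)$ has a descendant $Y$ of order at most $Q_1$ with
\[d(Y)\leq\gamma_0h(Y),\qquad Q_1^{-1}h(X^0)\leq h(Y)\leq\gamma_0^{-C_1}h(X^0).\]
\end{proposition}
\begin{proof}
Choose powers of two $s,s',\tau$ and $1/\eta$ in this order, each sufficiently large in terms of $\varepsilon$ and its predecessors. Let $u,t$ be as in Theorem \ref{thm:carry}, and put $n_*=2\tau^2u$ and $Q=2n_*/(\eta^2\gamma_0)$. Write $\gamma(Y)=d(Y)/h(Y)$.

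\step{I} The iteration.

Start from $Y=X^0$. As long as $\gamma(Y)>\gamma_0$, we replace $Y$ by a descendant $Y'$ of order at most $Q$ which is of one of two types:
\begin{enumerate}[(1)]
\item $h(Y)/Q\leq h(Y')\leq h(Y)$ and $\gamma(Y')\leq(1-1/Q)\gamma(Y)$;
\item $h(Y)\leq h(Y')\leq7n_*\eta^{-1}h(Y)$ and $\gamma(Y')\leq(1-\eta)\gamma(Y)$.
\end{enumerate}
There are at most $1+Q\log(1/\gamma_0)$ replacements, and at most $1+\eta^{-1}\log(1/\gamma_0)$ of them are of type (2). Since $n_*$ and $\eta$ depend only on $\varepsilon$, it suffices to prove that a replacement is always possible.

Assume that none is possible at $Y$, where $\gamma_0<\gamma:=\gamma(Y)\leq1-\varepsilon$. Put $\Delta(\cdot)=d(\cdot)-\gamma h(\cdot)$. The inequality in \eqref{eq:fibring} remains true with $\Delta$ in place of $d$. A descendant $Y'$ of order at most $Q$ satisfies
\begin{equation}\label{eq:Delta}
\Delta(Y')\geq\begin{cases}-\gamma h(Y)/Q,&h(Y')\leq h(Y),\\-\eta\gamma h(Y'),&h(Y)\leq h(Y')\leq7n_*\eta^{-1}h(Y).\end{cases}
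\end{equation}

\step{II} A source which is almost invariant under multiplication by $2$.

Let $L=\lceil1/(\eta\gamma)\rceil$ and $X=\sum_{l<L}2^lY^{(l)}$, with independent copies $Y^{(l)}$ of $Y$. For any source $V$, the function $j\mapsto h(\sum_{l<j}2^lV^{(l)})$ vanishes at $0$. It is concave, because its increments $[V:\sum_{i=1}^j2^{-i}V^{(i)}]$ are non-increasing. We also have $[2Y:Y]\leq[2Y:S_2(Y)]+d(Y)\leq3d(Y)$. Hence $h(Y)\leq h(X)\leq7\eta^{-1}h(Y)$.

From now on $S_n,h_n,e_n,D$ and $Z$ refer to $X$. Since $D(n,t)$ is a subsum of $\sum_{l<L+t}2^lS_{tn}(Y)^{(l)}$, concavity gives
\begin{equation}\label{eq:folner}
h(D(n,t))\leq(1+t\eta\gamma)h_{tn}.
\end{equation}

By \eqref{eq:fibring} and the first case of \eqref{eq:Delta}, $\Delta(X)\leq L\gamma h(Y)/Q\leq\eta\gamma h_1$. By \eqref{eq:Delta}, every descendant of $X$ of order at most $n_*$ has $\Delta\geq-n_*\eta\gamma h_1$. Apply \eqref{eq:fibring} to copies of $X$, then to two copies of $S_u$, and then to copies of $Z$. This shows that the quantities
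\[\Delta(S_m),\ J_m(X)\quad(m\leq n_*),\qquad\Delta(Z),\qquad J_m(Z)\quad(m\leq\tau^2)\]
are all $\mathcal{O}_\tau(\eta\gamma h_1)$. Define $\alpha<1$ by $2^\alpha=2-\varepsilon/2$. As $\eta$ is small, for dyadic $m\leq n_*$ we obtain
\begin{equation}\label{eq:regular}
1+\gamma/2\leq h_{2m}/h_m\leq\min\{1+2\gamma,2^\alpha\},\qquad me_m\leq4\gamma h_m.
\end{equation}
The last bound follows from $me_m\leq2(h_m-h_{m/2})$ when $m\geq2$.

\step{III} The contradiction.

Apply Theorem \ref{thm:carry} with $r=\tau^2/s'$, $a=ru/s$, and with $n$ the power of $2$ in $(a/(4t),a/(2t)]$. By \eqref{eq:folner} and \eqref{eq:regular},
\[h(D(n,t))\leq h_{a/2}+t\eta\gamma h_a,\qquad h(Z)\geq(1-2\gamma)h_u\geq h_a-\mathcal{O}(t\gamma h_a).\]
Estimating the five terms of \eqref{eq:carry} in turn, we get
\[[S_a:D(n,t)]\lesssim\Big(s^{\alpha-1}+\frac{(ss')^\alpha}{s'}+\frac{t^2ss'}{\tau}+\frac t\tau+\mathcal{O}_\tau(\eta)\Big)\gamma h_a.\]
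By the choice of parameters, $[S_a:D(n,t)]\leq\gamma h_a/10$. Thus $h_a-h_{a/2}\leq\gamma h_a/5$. However, \eqref{eq:regular} gives $h_a-h_{a/2}\geq\gamma h_a/4$.
\end{proof}

\section{Proof of Theorem \ref{thm:dilate}}
We begin by putting \eqref{eq:ST} into a form that applies to sources. This needs a concentration estimate.

\begin{lemma}\label{lem:conc}
Let $U,V$ be independent random variables. Let $\mu,\pi$ be the laws of $U$ and $U-V$, and put $c(x)=\E\log(1/\pi(x-V))$. Then each of
\[\log(1/\mu(U)),\qquad\log(1/\pi(U-V)),\qquad c(U)\]
has $L^1$ distance $\mathcal{O}(\dist(U,V)+1)$ from the constant $\HH(V)$.
\end{lemma}
\begin{proof}
Call the first two variables $f$ and $g$. Gibbs' inequality gives $c(x)\geq\HH(V)$, so $\E|c(U)-\HH(V)|=\HH(U-V)-\HH(V)\leq2\dist(U,V)$. Since $\E e^{f-g}\leq1$, we have $\E(f-g)_+\leq1$. Also $\E(g-f)\leq2\dist(U,V)$, so $\E|f-g|\leq2\dist(U,V)+2$. Finally $c(U)=\E(g\mid U)$, which gives $\E|f-c(U)|\leq\E|f-g|$.
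\end{proof}

\begin{lemma}\label{lem:ST}
Let $Y$ be a symmetric source and $T\subset\F$ non-empty. If $[\lambda Y:Y]\leq\beta$ for all $\lambda\in T$, then
\[\beta+1\gtrsim\min\{\log|T|,\,h(Y),\,\log p-h(Y)\}.\]
\end{lemma}
\begin{proof}
We may assume $0\notin T$. Write $h=h(Y)$, and let $Y_\omega$ have the conditional law of $Y$ given $\omega$. By symmetry, $[\lambda Y:Y]=\E\dist(\lambda Y_\omega,Y_{\omega'})$ for independent labels $\omega,\omega'$. In particular $\E|\HH(Y_\omega)-h|\leq2\beta$.

Take $\lambda$ uniform on $T$. By Lemma \ref{lem:conc} and Markov's inequality, we can fix $\omega,\omega'$ and $R\lesssim\beta+1$ so that the following has probability at least $1/2$. The independent samples $x$ of $Y_\omega$ and $y$ of $Y_{\omega'}$, and the value $z=\lambda x-y$, all have mass between $e^{-h-R}$ and $e^{-h+R}$ under their respective laws given $\lambda$.

This event involves at most $e^{2h+2R}$ points $(x,y)$ and at most $|T|e^{h+R}$ lines $\{\lambda x-y=z\}$. It produces at least $\frac12|T|e^{2h-2R}$ incidences between them. Hence \eqref{eq:ST} yields
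\[e^{-5R}\lesssim e^h/p+|T|^{-1/3}+|T|^{-1}+e^{-h}.\qedhere\]
\end{proof}

For the rest of this section, $k$ is large and
\[M=2^k,\qquad D_0=2^{k^2},\qquad N_0=\exp(\exp(k^{150})).\]
For non-empty $\G\subset(\F^*)^n$, let $\Omega(\G)=\{w\in\F^*:w\G\cap\G\neq\varnothing\}$. This set contains $1$ and is closed under inversion. The next lemma is the only place where conditions (a) and (b) are used, apart from ensuring that $\Lambda$ is large.

\begin{lemma}\label{lem:powers}
Let $\Lambda$ be as in Theorem \ref{thm:dilate}. There is a non-empty $P\subset\Lambda\cup(\Lambda^{(2)}/\Lambda^{(2)})$ with the following property. For every $n\leq N_0$ and every $\G\subset P^n$ of density at least $2/3$, there is $T\subset\F^*$ such that $|T|\geq|\Lambda|^{1/2}$ and $x^j\in\Omega(\G)^{(2)}$ for all $x\in T$ and $1\leq j\leq D_0$.
\end{lemma}
\begin{proof}
In case (a), take $P=\Lambda$. For each $j\leq D_0$, choose a maximal $E_j\subset\{x^j:x\in P\}$ such that the sets $w\G$, $w\in E_j$, are disjoint. They lie in $(P^{(j+1)})^n$, so Pl\"unnecke's inequality gives $|E_j|\leq2K^{(j+1)n}$. By maximality, $x^j\in E_j\cdot\Omega(\G)$ for every $x\in P$. By pigeonholing, there is $P'\subset P$ with $|P'|\geq(2K)^{-2D_0^2N_0}|P|\geq|\Lambda|^{1/2}$ whose elements use the same member of $E_j$ for each $j$. Take $T=P'/x_0$ with $x_0\in P'$.

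In case (b), we use Sanders' Bogolyubov-Ruzsa lemma \cite[Theorem 1.1]{San}. It states that $\Lambda^{(2)}/\Lambda^{(2)}$ contains a proper coset progression
\[P=\Gamma_0\cdot\{g_1^{n_1}\cdots g_r^{n_r}:|n_i|\leq L_i\},\qquad r\lesssim(\log2K)^6,\quad|P|\geq e^{-\mathcal{O}((\log2K)^7)}|\Lambda|.\]
Here $\Gamma_0$ is a subgroup, and proper means that all the products are distinct. Let $T$ be the subset with $|n_i|\leq L_i/(10rD_0N_0)$. Then $|T|\geq(30rD_0N_0)^{-r}|P|\geq|\Lambda|^{1/2}$. For $x\in T$ and $j\leq D_0$, we have $|x^jP\setminus P|\leq|P|/(10N_0)$. So $x^j\G\cap P^n$ has density at least $2/3-1/10$ in $P^n$, and it must meet $\G$.
\end{proof}

We now come to the arithmetic input. Let $y\lesssim k\log k$ be the $k$-th prime.

\begin{lemma}\label{lem:frobenius}
Let $T,E\subset\F^*$ satisfy $|T|\geq\exp(k^3)$ and $\log|ME|\leq M^{1/4}\log|T|$. Assume $x^j\in E$ for all $x\in T$ and $1\leq j\leq D_0$. Then there are a non-zero $\sigma\in ME-ME$ and an integer $q\in[2^{240k},D_0]$ prime to $p$, such that $\sigma/q$ is a signed sum of at most $4kM^y$ products, each of at most $y$ elements of $E$.
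\end{lemma}
\begin{proof}
For each of the $M$ subsets $I$ of the first $k$ primes, put $n_I=\prod_{\ell\in I}\ell\leq D_0$ and
\[f_I(x)=x_1^{n_I}+\dots+x_M^{n_I},\qquad x\in T^M.\]
The $n_I$ are distinct, and they are prime to $p$ since $p>|T|>y$. So the Jacobian of $(f_I)_I$ is a non-zero polynomial of degree less than $D_0$ in each variable. It vanishes on at most half of $T^M$. By B\'ezout's theorem, each fibre of $(f_I)_I$ has at most $D_0^M$ non-singular points. Hence $(f_I)_I$ takes at least $|T|^{M/2}$ values on $T^M$.

There are at most $M^{1/2}$ sets with $|I|<k/10$, and each $f_I$ takes values in $ME$. So these coordinates jointly take at most $|T|^{M^{3/4}}$ values. We can therefore find $x,x'\in T^M$ which agree in these coordinates but not in all. Choose a minimal $I$ with $\sigma:=f_I(x)-f_I(x')\neq0$, and let $q=n_I$. Then $q\geq\lceil k/10\rceil!\geq2^{240k}$.

For $\ell\in I$, the multinomial theorem gives $f_I=f_{I\setminus\{\ell\}}^{\,\ell}-\ell g_\ell$, where $g_\ell$ is a sum of $(M^\ell-M)/\ell$ products of $\ell$ elements of $E$. By the minimality of $I$,
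\[\sigma/\ell=g_\ell(x')-g_\ell(x).\]
Finally, write $1/q=\sum_{\ell\in I}a_\ell/\ell-a_0$ with integers $0\leq a_\ell<\ell$ and $0\leq a_0<k$, and multiply by $\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dilate}]
Put $h_*=\HH(U)$, and assume $\dist(U,\lambda U)<k^{-400}h_*$ for all $\lambda\in\Lambda$. Let $P$ be given by Lemma \ref{lem:powers}. Consider the symmetric source $X^0=\pm\lambda U$. Here the sign and $\lambda\in P$ are uniform and independent of $U$ and of each other, and they form the label. We have $h(X^0)=h_*$, and the triangle inequality gives $d(X^0)\lesssim k^{-400}h_*$.

The label of a descendant $Y$ of order $n$ includes a uniform vector $\bl\in P^n$. Let $Y^{\bl}$ be the source obtained by fixing its value. For any source $V$,
\[[V:Y]=\E[V:Y^{\bl}],\qquad[Y:V]=\E[Y^{\bl}:V].\]
Since descendants are defined by linear forms, $Y^{w\bl}$ is a copy of $wY^{\bl}$ whenever $\bl,w\bl\in P^n$. In that case, for any sources $V,V'$,
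\begin{equation}\label{eq:transfer}
[wV:V']\leq[V:Y^{\bl}]+[Y^{w\bl}:V'].
\end{equation}

\step{I} Construction of a minimizer.

Let $Q=2^{k^{140}}$ and $\eta=k^{-380}$. Starting from $Y=X^0$, replace $Y$ by a descendant $Y'$ of order at most $Q$ whenever
\[d(Y')+\eta|h(Y')-h(Y)|\leq(1-Q^{-2})d(Y).\]
Throughout this process, $|h(Y)-h_*|\leq d(X^0)/\eta\lesssim k^{-20}h_*$.

During the first $kQ^2$ replacements, the order of $Y$ over $X^0$ is at most $N_0/Q$. Let $\G$ be the set of $\bl$ for which both $[Y:Y^{\bl}]$ and $[Y^{\bl}:Y]$ are at most $6d(Y)$. It has density at least $2/3$. By \eqref{eq:transfer}, $[wY:Y]\leq12d(Y)$ for $w\in\Omega(\G)$, and hence $[wY:Y]\leq24d(Y)$ for $w\in\Omega(\G)^{(2)}$. Lemmas \ref{lem:powers} and \ref{lem:ST} give $d(Y)\gtrsim2^{-k/5}h_*$. On the other hand, $kQ^2$ replacements would force $d(Y)\leq e^{-k}h_*$.

So the process stops earlier, at a source $X$. Write $d=d(X)>0$, and let $S_n,h_n,e_n,D$ refer to $X$. Every descendant $Y'$ of $X$ of order at most $Q$ satisfies
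\begin{equation}\label{eq:minimal}
d(Y')\geq(1-Q^{-2})d-\eta|h(Y')-h_1|.
\end{equation}
Together with \eqref{eq:fibring}, this gives $d(S_n)+J_n(X)\leq d+d/Q+\eta(h_n-h_1)$ for $n\leq Q$. By induction over dyadic $n$, we get $h_n-h_1\lesssim d\log n$. Put $\theta=\eta\log_2Q=k^{-240}$. Using \eqref{eq:minimal} again, we obtain for all $n\leq Q$
\begin{equation}\label{eq:gaussian}
d(S_n)=(1+\mathcal{O}(\theta))d,\qquad J_n(X)\lesssim\theta d,\qquad e_n\lesssim d/n.
\end{equation}
Every source below involves at most $\exp(\mathcal{O}(k^{135}))\leq Q$ copies of $X$, so these estimates apply. Since $D(m,L)$ is a sum of fewer than $2^L$ dependent copies of $S_m$, we have $[D(m,L):S_{4^Lm}]\leq2^L[S_m:S_{2^Lm}]\lesssim d$. Hence
\begin{equation}\label{eq:box}
h_m\leq h(D(m,L))\leq h_m+\mathcal{O}(Ld).
\end{equation}

\step{II} Carrying.

Let $s\in[k^9,2k^9)$ be a power of $2$ and $\tau=s^5$. Then $u=2^{s^{15}}$ and $t\leq16\log_2s$ in Theorem \ref{thm:carry}. We apply that theorem to the source $S_b$, for a positive integer $b$.

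The corresponding source $Z$ has $h(Z)=h_{bu}-d(S_{bu})$. By \eqref{eq:fibring}, $d(Z)\leq2d(S_{bu})-d(S_{2bu})\leq(1+\mathcal{O}(\theta))d$. The sources occurring in Lemma \ref{lem:fibring} for sums of at most $\tau^2$ copies of $Z$ have entropy within $\tau^2d(Z)$ of $h(Z)$, and hence within $\mathcal{O}(d\log Q)$ of $h_1$. So \eqref{eq:fibring}, \eqref{eq:minimal} and \eqref{eq:gaussian} allow us to take $\kappa\lesssim\tau^2\theta d$.

Choose $r=s^9$, $a=s^8u$ and $n=s^6u$. By \eqref{eq:gaussian}, \eqref{eq:box} and $s^{26}\theta\lesssim1$, every term of \eqref{eq:carry} is $\mathcal{O}(td/s)$. Thus
\[[S_{sm}:D(m/s,t)]\lesssim td/s\qquad\text{for }m=s^7ub.\]
Apply this to each of the $L$ terms of $D(sm,L)$. Each power of $2$ then receives at most $tm/s\leq m$ summands, so $[D(sm,L):D(m,L+t)]\lesssim Ltd/s$. From now on fix $m=s^7u$. Iterating $j$ times, we obtain
\begin{equation}\label{eq:iterated}
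[D(s^jm,L):D(m,L+jt)]\lesssim\frac{(L+jt)^2d}{s}\leq\frac dk\qquad\text{if }L+jt\leq k^4.
\end{equation}

\step{III} Multiplication by many elements.

Regard all $S_n$, $n\leq Q$, as partial sums of the same $Q$ copies of $X$. They are descendants of $X^0$ of order at most $N_0$. Let $\G$ be the set of $\bl$ such that
\[[S_b:S_{nb}^{\bl}]\leq Md/n,\qquad[S_{nb}^{\bl}:S_{n^2b}]\leq Md/n\]
for all dyadic $b,n$ with $n^2b\leq Q$. By \eqref{eq:gaussian} and Markov's inequality, its density is $1-\mathcal{O}((\log Q)^2/M)\geq2/3$. Write $\Omega=\Omega(\G)$.

By \eqref{eq:transfer}, $[wS_b:S_{n^2b}]\leq2Md/n$ for $w\in\Omega$. Hence $[wS_b:S_{n^{2i}b}]\leq2iMd/n$ for $w\in\Omega^{(i)}$. Suppose $W$ is a sum of at most $v$ possibly dependent terms, each a copy of $\pm wS_b$ for some $w\in\Omega^{(i)}$. Then Lemma \ref{lem:bracket}(iv) gives
\begin{equation}\label{eq:multiply}
[W:S_{vn^{2i}b}]\leq2ivMd/n.
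\end{equation}

Let $E=\Omega^{(2)}$ and $\lambda\in ME$. Taking $b=1$, $i=2$, $v=M$ and $n=M^2$ gives $[\lambda X:S_{M^9}]\lesssim d$. Therefore $[\lambda X:X]\lesssim kd\lesssim k^{-399}h_*$. Both $h_1$ and $\log p-h_1$ are $\gtrsim h_*$, so Lemma \ref{lem:ST} shows that
\[\log|ME|\leq h_*\leq\tfrac12M^{1/4}\log|\Lambda|.\]
Now Lemmas \ref{lem:powers} and \ref{lem:frobenius} provide $\sigma$ and $q$.

\step{IV} Multiplication by $\sigma/q$.

Let $L=k^4$ and $L'=L-240k$. For $l<L$, write $2^l=a_lq+b_l$ with integers $0\leq b_l<q$ and $0\leq a_l<2^{L'}$. Then
\[\frac\sigma qD(m,L)=W_1+W_2,\qquad W_1=\sum_{l<L}a_l\sigma S_m^{(l)},\quad W_2=\sum_{l<L}b_l\frac\sigma qS_m^{(l)}.\]

Expanding each $a_l$ in binary, we have $W_1=\sum_{l<L'}2^lW_{1,l}$, where every $W_{1,l}$ has at most $2ML$ terms $\pm wS_m$ with $w\in\Omega^{(2)}$. By \eqref{eq:multiply} with $n=M^3$,
\[[W_1:D(M^{14}m,L')]\lesssim L^2d/M\leq d/k.\]

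The sum $W_2$ has at most $v=4kM^yqL$ terms $\pm wS_m$ with $w\in\Omega^{(2y)}$, and $\log v\lesssim k^2\log k$. Take a dyadic $n\in[M^2v,2M^2v)$ and the least $j$ with $s^j\geq vn^{4y}$. Then $jt\lesssim k^3(\log k)^2$, so $1+jt\leq L'$. By \eqref{eq:multiply} and \eqref{eq:iterated},
\[[W_2:D(m,L')]\leq[W_2:S_{s^jm}]+[S_{s^jm}:D(m,1+jt)]\lesssim d/k.\]

Put $Y'=D(2M^{14}m,L')$. Multiplication by $\sigma/q\neq0$ preserves entropy, so the last two estimates give
\[h(D(m,L))\leq h(Y')+\mathcal{O}(d/k).\]
On the other hand, the least $j$ with $s^j\geq4M^{14}$ satisfies $s^j\leq M^{15}$, and hence $jt\leq240k$. By \eqref{eq:iterated},
\[h(Y')+d(Y')=h(D(4M^{14}m,L'))\leq h(D(m,L))+\mathcal{O}(d/k).\]
Thus $d(Y')\lesssim d/k$. However, $|h(Y')-h_1|\lesssim d\log Q$ by \eqref{eq:box}, so \eqref{eq:minimal} gives $d(Y')\geq d/2$. This is a contradiction for large $k$.
\end{proof}

\section{Applications to Sum-Product Estimates}
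This section contains the proofs of Theorem \ref{thm:main} and Corollary \ref{cor:many}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $A_0=A\cup(-A)$ and $\delta=\log|A_0|$, so that $|A_0\cdot A_0|\leq2K|A_0|$. Let $X$ be uniform on $A_0$, with trivial label. Fix $n_0=2^j\geq8/\varepsilon^2$ and put $\varepsilon'=\varepsilon/(4j)$. Choose $k$ large in terms of $\varepsilon$, and then $C$ and $1/c$ large in terms of $\varepsilon$ and $k$. We may assume $\delta\geq C\log2K$, since otherwise $|A+B|\geq|B|$ suffices. We claim that
\begin{equation}\label{eq:claim}
d(S_n)>(1-\varepsilon')h_n\qquad\text{for all }n\leq n_0.
\end{equation}

\step{I} Assume \eqref{eq:claim} fails. Proposition \ref{prop:amplify} gives a descendant $Y$ of $X$, of order $n\lesssim_{\varepsilon,k}1$, such that
\[d(Y)\leq k^{-401}h(Y),\qquad\delta\lesssim_{\varepsilon,k}h(Y)\leq k^{\mathcal{O}_\varepsilon(1)}\delta.\]
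Thus $Y=f(x)$ with label $\omega=g(x)$, where $f,g$ are linear maps and $x$ is uniform on $A_0^n$. Let $Y_\omega$ have the conditional law $\mu_\omega$. By symmetry and averaging, some $U=Y_{\omega_0}$ satisfies $\E\dist(Y_\omega,U)\leq d(Y)$. In particular $|\HH(U)-h(Y)|\leq2d(Y)$.

Let $c_\omega$ be the function of Lemma \ref{lem:conc} for the pair $(Y_\omega,U)$. By that lemma, there are $R\lesssim d(Y)+1$ and a set $\G\subset A_0^n$ of density at least $1/2$ such that
\begin{equation}\label{eq:good}
\mu_{g(x)}(f(x))\leq e^{R-\HH(U)},\qquad c_{g(x)}(f(x))\leq\HH(U)+R\qquad\text{for }x\in\G.
\end{equation}

\step{II} We show that $U$ is close to many of its dilates.

The sets $a\G$, $a\in A_0$, lie in $(A_0\cdot A_0)^n$. Put $\beta=\frac18(2K)^{-n}$. By Cauchy-Schwarz, the average of $|a\G\cap a'\G|$ over $a,a'\in A_0$ is at least $2\beta|A_0|^n$. So for some $a'$, there is $\Lambda\subset A_0/a'$ with $|\Lambda|\geq\beta|A_0|$ and $|\G\cap\lambda\G|\geq\beta|A_0|^n$ for all $\lambda\in\Lambda$. Note that $|\Lambda\cdot\Lambda|\leq2K\beta^{-1}|\Lambda|$.

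Fix $\lambda\in\Lambda$, and choose a fibre $\{x\in A_0^n:g(x)=\omega\}$ in which $\G\cap\lambda\G$ has density at least $\beta$. Let $V=f(x)$, where $x$ is uniform on this part of the fibre and independent of $U$. The first bound in \eqref{eq:good} gives $\HH(V)\geq\HH(U)-R-\log(1/\beta)$. The second bound and Gibbs' inequality give $\HH(V-U)\leq\E c_\omega(V)\leq\HH(U)+R$. Since $x/\lambda\in\G$ and $g(x/\lambda)=\omega/\lambda$ is fixed, we also have $\HH(V/\lambda-U)\leq\HH(U)+R$. Therefore
\[\dist(U,\lambda U)\leq\dist(U,V)+\dist(V,\lambda U)\lesssim k^{-401}\HH(U)+n\log2K.\]

Since $\delta\geq C\log2K$, this gives $\dist(U,\lambda U)<k^{-400}\HH(U)$. For the same reason, $\log|\Lambda|\geq\delta/2$, $\HH(U)\geq2^k$, and $\Lambda$ satisfies condition (a) with its doubling constant $2K/\beta$. The choices of $k$ and $c$ ensure $\HH(U)\leq\min\{2^{k/5}\log|\Lambda|,0.9\log p\}$. This contradicts Theorem \ref{thm:dilate}, so \eqref{eq:claim} holds.

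\step{III} By \eqref{eq:claim}, $h_{n_0}\geq(2-\varepsilon')^j\delta\geq(1-\varepsilon/8)n_0\delta$. We may assume $B\neq\varnothing$. Let $W$ be uniform on $B$ and independent of $X$. Then $h_{n_0}\leq\HH(W)+n_0[X:W]$ and $\HH(W)\leq\delta/\varepsilon\leq\varepsilon n_0\delta/8$. Hence
\[\HH(X\mid X+W)=\delta-[X:W]\leq\varepsilon\delta/4.\]
The event $X\in A$ has probability at least $1/2$, so $\HH(X\mid X+W,\,X\in A)\leq\varepsilon\delta/2\leq\varepsilon\log|A|$. We conclude that
\[\log|A+B|\geq\HH(X+W\mid X\in A)\geq(1-\varepsilon)\log|A|+\log|B|.\qedhere\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:many}]
Apply Theorem \ref{thm:main}, with $\varepsilon/m$ in place of $\varepsilon$, to $B=A,2A,\dots,(m-1)A$ in turn.
\end{proof}

\section{Gauss Sums and Waring's Problem}
We need the Balog-Szemer\'edi-Gowers theorem \cite[Theorem 2.29]{TV} in the following form. Let $\alpha\leq1/2$, and suppose that some $\alpha|A_1||A_2|$ or more pairs of $A_1\times A_2$ have at most $K'(|A_1||A_2|)^{1/2}$ distinct sums. Then there are $A_i'\subset A_i$ with
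\[|A_i'|\geq\alpha^{\mathcal{O}(1)}|A_i|,\qquad|A_1'+A_2'|\leq\alpha^{-\mathcal{O}(1)}K'^3(|A_1||A_2|)^{1/2}.\]
It matters here that the densities do not depend on $K'$, which may be much larger than $|\Gamma|$.

\begin{proof}[Proof of Theorem \ref{thm:gauss}]
We may assume $p$ is large. Put
\[k=\lceil10(\log\log p)^{1/500}\rceil,\qquad\gamma=k^{-402},\qquad J=k^{403},\qquad m=2^J.\]
Then $2^{k/5}\log|\Gamma|\geq2\log p$ and $\log|\Gamma|=(\log p)^{1-o(1)}$, while $m$ and $\exp(k^{160})$ are $(\log p)^{o(1)}$. We call a number \emph{large} if it is at least $\exp(-(\log p)^{1/10+o(1)})$. Let $\varphi(\xi)=|\Gamma|^{-1}\sum_{x\in\Gamma}e_p(\xi x)$, and assume $|\varphi(\xi)|\geq\exp(-(\log p)^{1/10})$ for some $\xi\neq0$.

\step{I} Concentration on a small set.

Let $\nu_j$ be the law of $\sum_{i\leq2^j}(x_i-x_i')$, where the $x_i,x_i'$ are independent and uniform on $\Gamma$. It is $\Gamma$-invariant. Let $S,S'$ be independent with law $\nu_J$. Since $\varphi$ is $\Gamma$-invariant, $\E\varphi(\xi S)=|\varphi(\xi)|^{2m}$. By H\"older's inequality,
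\[\E e_p(\xi SS')=\E|\varphi(\xi S)|^{2m}\geq|\varphi(\xi)|^{4m^2}=:\theta,\]
and $\theta$ is large. Put $E=\{x:\nu_J(x)\geq p^{-2/3}\}$, so $|E|\leq p^{2/3}$. By Plancherel, the pairs with $S,S'\notin E$ contribute at most $p^{1/2-2/3}$ to the left side. Hence $\nu_J(E)\geq\theta/4$.

\step{II} A scale with small doubling.

For $0\leq j\leq J$, let $\theta_j=4^{j-J-1}\theta$, and let $N_j$ be the least size of a set of $\nu_j$-measure at least $\theta_j$. Then $N_j\geq\theta_0|\Gamma|\geq|\Gamma|^{1/2}$ and $N_J\leq p^{2/3}$. Since $(1+\gamma)^J\geq2^k$, some $j<J$ satisfies $N_{j+1}\leq N_j^{1+\gamma}$. For the largest such $j$ we also have $N_{j+1}\leq p^{2/3}$.

Let $x,y$ be independent with law $\nu_j$. With probability at least $4\theta_j$, their sum lies in a fixed set of size $N_{j+1}$. The atoms of $\nu_j$ with mass above $1/N_j$ have total mass less than $\theta_j$, and those with mass below $p^{-2}$ have total mass at most $1/p$. Discard these atoms and group the others dyadically by mass.

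We obtain $\Gamma$-invariant sets $A_1,A_2$ and a large $\alpha\sim\theta_j/(\log p)^2$ such that $\nu_j(A_i)\geq\alpha$, and at least $\alpha|A_1||A_2|$ pairs have their sum in the fixed set. In particular $\alpha N_j\leq|A_i|\leq N_{j+1}/\alpha$. The Balog-Szemer\'edi-Gowers theorem, with $K'=N_j^\gamma/\alpha$, gives $A_i'\subset A_i$ of large density. Let $U,V$ be uniform on $A_1',-A_2'$. Then $\frac13\log|\Gamma|\leq\HH(U)\leq0.9\log p$ and
\begin{equation}\label{eq:bsg}
|A_1'+A_2'|\leq e^{\mathcal{O}(\gamma\HH(U))}(|A_1'||A_2'|)^{1/2}.
\end{equation}

\step{III} Dilates.

Let $\beta=|A_1'|/|A_1|$, which is large. Since $A_1$ is $\Gamma$-invariant, Cauchy-Schwarz shows that the average of $|A_1'\cap\lambda A_1'|$ over $\lambda\in\Gamma$ is at least $\beta|A_1'|$. Thus
\[\Lambda=\{\lambda\in\Gamma:|A_1'\cap\lambda A_1'|\geq\beta|A_1'|/2\}\]
has at least $\beta|\Gamma|/2$ elements. So $2^{k/5}\log|\Lambda|\geq\log p$, and $\Lambda$ satisfies condition (b) with $K=2/\beta$.

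For $\lambda\in\Lambda$, let $W$ be uniform on $A_1'\cap\lambda A_1'$. By \eqref{eq:bsg}, consecutive members of the sequence $U,V,W,\lambda V,\lambda U$ are at distance $\mathcal{O}(\gamma\HH(U))$. Hence $\dist(U,\lambda U)\lesssim k^{-402}\HH(U)$ for all $\lambda\in\Lambda$, which contradicts Theorem \ref{thm:dilate}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:waring}]
Choose $k\lesssim\log(2/\varepsilon)$ which is admissible in Theorem \ref{thm:dilate} and satisfies $2^{k/5}\geq1/\varepsilon$. Let $E_0=\Gamma$ and $E_{j+1}=E_j+E_j$. Each $E_j$ is $\Gamma$-invariant. While $|E_j|\leq p^{0.9}$, apply Theorem \ref{thm:dilate} with $\Lambda=\Gamma$ and $U$ uniform on $E_j$ to get
\[k^{-400}\log|E_j|\leq\dist(U,U)\leq2\dist(U,-U)\leq2\log(|E_{j+1}|/|E_j|).\]
Therefore $|E_J|>p^{0.9}$ for some $J\lesssim k^{401}$.

By Plancherel, $|\sum_{x,y\in E_J}e_p(\xi xy)|\leq p^{1/2}|E_J|$ for $\xi\neq0$. So every element of $\F$ has at least $|E_J|^6/p-p^{3/2}|E_J|^3>0$ representations as $x_1y_1+x_2y_2+x_3y_3$ with $x_i,y_i\in E_J$. Expanding the products, we obtain $m\Gamma=\F$ with $m=3\cdot4^J$.
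\end{proof}

\end{document}
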